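\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{notation}{Notation}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\la}[1]{\mathfrak{#1}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\diag}{\operatorname{diag}}

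\title{Limit distributions of expanding translates of smooth submanifolds on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a semisimple subgroup of a Lie group $L$, with a dense orbit on a finite volume space $L/\Lambda$. Shah showed that expanding translates of pieces of a horospherical subgroup of $G$ become equidistributed. We replace the horospherical subgroup by any smooth submanifold of $G$ with semistable jets, and we give a necessary and sufficient condition for the equidistribution of its translates by an arbitrary sequence of diagonal elements diverging in each simple factor. Such a criterion was known for analytic curves and one-parameter subgroups, and for smooth curves in a few special groups. When $G$ is simple, $\Lambda$ is arithmetic and the jets are stable, we also show that the trajectory of almost every point of the submanifold is equidistributed, along any given separated sequence of times. As an application, the weighted Dirichlet theorem cannot be improved at almost every point of a nondegenerate smooth manifold of $m\times n$ matrices.
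\end{abstract}

\section{Introduction}

Let $\Lambda$ be a lattice in a Lie group $L$, and let $G$ be a semisimple subgroup with a dense orbit on $L/\Lambda$. Shah \cite[Theorem~1.4]{Sh96} proved that an absolutely continuous measure on an expanding horospherical subgroup $U^+$ of $G$, projected to $L/\Lambda$ and translated by the corresponding diagonal elements, converges to the invariant measure. Diophantine approximation leads one to consider measures of much smaller dimension (see \cite{KW,ShICM}).

\begin{question}\label{que}
For which smooth submanifolds of $G$, and which divergent sequences of diagonal elements, do the translates become equidistributed? When is the trajectory of almost every point of the submanifold equidistributed?
\end{question}

For analytic curves in the horosphere $\RR^n$ of $\SL_{n+1}(\RR)$ the first part was treated by Shah \cite{Sh09a,Sh10}. The most general result is due to P.~Yang \cite{Y}. It gives a necessary and sufficient condition for any semisimple $G$, an algebraic one-parameter subgroup, and an analytic curve lying in no unstable Schubert variety. For smooth curves the linearization technique does not apply directly. Results have been obtained for $\SO(n,1)$ by Shah \cite{Sh09b}, for the horosphere $\RR^n$ of $\SL_{n+1}(\RR)$ by Shah and Yang \cite{SY1}, and for products of groups $\SO(n,1)$ by Shin \cite{Shin}, each by a computation particular to the group. The difficulty of combining smooth maps with invariant theory is pointed out in \cite[\S1.2]{SY2}.

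The second part was answered by Shi \cite{Shi} for horospherical subgroups. On the space of unimodular lattices it was studied by Solan and Wieser \cite{SW} for nondegenerate analytic curves in abelian horospheres, and by Shah and Yang \cite{SY3} for affine subspaces of $\RR^n$.

In this paper we treat both parts for smooth maps into general groups.

\begin{notation}\label{not:main}
Let $L$ be a connected Lie group, $\Lambda$ a lattice, $\pi:L\to L/\Lambda$ the quotient map, and $\mu_L$ the invariant probability measure. Let $G$ be a connected semisimple Lie subgroup of $L$, with finite centre and no compact factors, such that $\pi(G)$ is dense. Let $\la a$ be a maximal $\RR$-diagonalizable abelian subalgebra of $\la g$. Let $\{a_i\}$ be a sequence in $\exp\la a$ whose projection to each simple factor of $G$ tends to infinity.

Let $\Omega\subset\RR^d$ be open and $\phi:\Omega\to G$ a $C^\infty$ map. All representations are finite dimensional. Given a representation $V$ of $G$ and a multi-index $\beta$, we write $\phi^{(\beta)}(s)$ for the partial derivative of $\phi$ regarded as a map into $\operatorname{End}(V)$.
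\end{notation}

\begin{definition}
We call $\phi$ \emph{semistable} at $s$ if for every representation $V$ of $G$ and every nonzero $v\in V$ there is $k$ such that
\[
\inf_i\ \max_{|\beta|\le k}\|a_i\phi^{(\beta)}(s)v\|>0 .
\]
We call $\phi$ \emph{stable} at $s$ if, whenever $v$ is not fixed by $G$, there is $k$ for which this maximum tends to infinity with $i$.
\end{definition}

Stability implies semistability. In the setting of \cite{Y}, $\phi$ is semistable at $s$ unless it is tangent there to infinite order to an unstable Schubert variety (remark~\ref{rem:schubert}).

Let $U$ be a conjugate in $L$ of a unipotent one-parameter subgroup of $G$. By Ratner's theorems \cite{R1,R2}, $\overline{\pi(U)}=\pi(H)$ for a closed connected subgroup $H\supset U$, and $\pi(H)$ carries an $H$-invariant probability measure $\mu_H$. The groups $H$ obtained in this way form a countable collection $\cH$, invariant under conjugation by $\Lambda$. Put $V_L=\bigoplus_l\wedge^l\la l$, and choose a nonzero $p_H\in\wedge^{\dim H}\la h\subset V_L$.

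\begin{theorem}\label{thm:main}
Let $\lambda$ be an absolutely continuous probability measure on $\Omega$, and suppose that $\phi$ is semistable at $\lambda$-almost every point. Let $\mu_i$ be the image of $\lambda$ under $s\mapsto a_i\pi(\phi(s))$.
\begin{enumerate}
\item The sequence $\{\mu_i\}$ is tight.
\item We have $\mu_i\to\mu_L$ if and only if $\|a_i\phi(s)p_H\|\to\infty$ in $\lambda$-measure for every $H\in\cH$ which is not normal in $L$.
\item In particular, if $\phi$ is stable at $\lambda$-almost every point, then $\mu_i\to\mu_L$.
\end{enumerate}
\end{theorem}

The exponential map of $U^+$ is stable by \cite[Corollary~5.1]{Sh96}, so Shah's theorem is a special case of (3). No relation is assumed between the rates at which different roots grow along $\{a_i\}$. The condition in (2) involves no derivatives. Along a suitable subsequence it says that $\phi$ meets each of countably many subvarieties in a null set. Semistability cannot be replaced by a condition of that kind (example~\ref{ex:flat}).

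We call $\Lambda$ \emph{arithmetic} if $L$ is the identity component of the real points of a $\QQ$-subgroup of $\SL_N$ and $\Lambda$ has finite index in $L\cap\SL_N(\ZZ)$. Nothing is assumed about the position of $G$ relative to the $\QQ$-structure. Thus, on conjugating $G$, the next result applies to every base point with a dense $G$-orbit.

\begin{theorem}\label{thm:pointwise}
Suppose that $G$ is simple and $\Lambda$ is arithmetic. Let $a_i=\exp(t_iX)$, where $0\ne X\in\la a$ and $\inf_i(t_{i+1}-t_i)>0$. If $\phi$ is stable almost everywhere, then for almost every $s\in\Omega$ and every $f\in C_c(L/\Lambda)$,
\[
\lim_{n\to\infty}\frac1n\sum_{i=1}^n f(a_i\pi(\phi(s)))=\int f\,d\mu_L .
\]
\end{theorem}

Taking $t_i=i$ and averaging $f$ over a unit time interval, we see that almost every $\pi(\phi(s))$ is Birkhoff generic for the flow $\exp(tX)$.

For the application, let $G=\SL_{m+n}(\RR)$. For an $m\times n$ matrix $Y$, and for $\mathbf t\in\RR_{>0}^{m+n}$ with $\sum_{j\le m}t_j=\sum_{j>m}t_j$, put
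\[
u(Y)=\begin{pmatrix}I_m&Y\\0&I_n\end{pmatrix},\qquad
a(\mathbf t)=\diag(e^{t_1},\dots,e^{t_m},e^{-t_{m+1}},\dots,e^{-t_{m+n}}).
\]
A smooth map $s\mapsto Y(s)$ is \emph{nondegenerate} at a point if no nontrivial linear combination of the minors of $Y$ (of all orders, the constant $1$ included) vanishes there to infinite order. This is the notion used in \cite{KMW}; for $m=1$ it is the usual one.

\begin{corollary}\label{cor:matrices}
Let $Y$ be nondegenerate almost everywhere on $\Omega$. Let $a_i=a(\mathbf t^{(i)})$, where $\min_jt^{(i)}_j\to\infty$. Then $\phi=u\circ Y$ is stable almost everywhere, so theorem~\ref{thm:main}(3) applies, as does theorem~\ref{thm:pointwise} for fixed weights. Moreover, for almost every $s$ and every $\epsilon<1$ there are infinitely many $i$ for which the system
\[
|(Y(s)\mathbf q-\mathbf p)_j|\le\epsilon e^{-t^{(i)}_j}\quad(1\le j\le m),\qquad
|q_j|\le\epsilon e^{t^{(i)}_{m+j}}\quad(1\le j\le n)
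\]
has no nonzero solution $(\mathbf p,\mathbf q)\in\ZZ^m\times\ZZ^n$.
\end{corollary}

This kind of non-improvability was known for vectors \cite{Sh10,SY1}, and for analytic curves of matrices with equal weights \cite{Y}. Nondegeneracy cannot be relaxed to the weak non-planarity of \cite{BKM} (example~\ref{ex:weak}).

Two limitations should be stated. We assume $C^\infty$ smoothness, whereas \cite{Sh09b,SY1} need only an explicit number of derivatives in their cases. Also, one would like the conclusion of theorem~\ref{thm:pointwise} for every semisimple $G$ and every lattice, under the hypotheses of theorem~\ref{thm:main}(2). We have not been able to prove this.

We now describe the proofs. As in \cite{Sh09b,SY1}, we cut the submanifold into shrinking pieces which are close to polynomial trajectories. By section~2, such a piece equidistributes unless a vector from a certain discrete set stays bounded on it. In section~3 we differentiate an exterior product to show that, at almost every point, semistability survives the shrinking. If all unbounded weights of $\{a_i\}$ grow at comparable rates, this leaves only finitely many vectors to consider. Otherwise infinitely many remain. We show that they behave in the same way under a slower sequence with fewer rates of growth, and we conclude by induction. For theorem~\ref{thm:pointwise}, in section~4 we turn the obstructing vectors into short vectors of an auxiliary lattice and obtain a summable bound for their probability.

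\section{A criterion for polynomial trajectories}

Let $B$ be the closed unit ball of $\RR^d$. We say that $\Theta:\RR^d\to G$ has degree at most $D$ if its composition with the adjoint representation of $L$ is a polynomial of degree at most $D$. Let $\nu_\Theta$ be the image under $\pi\circ\Theta$ of the normalized Lebesgue measure on $B$. Call $p\in V_L\setminus\{0\}$ \emph{discrete} if every bounded set contains only finitely many points of $\Lambda p$. For such $p$ put
\[
\sigma(\Theta,p)=\min_{\gamma\in\Lambda}\ \sup_{r\in B}\|\Theta(r)\gamma p\| .
\]

The following statement collects the non-divergence theorem of Dani and Margulis, Ratner's measure classification, and the linearization technique of \cite{DM}. We take it from \cite[Theorems~2.1, 2.2, 3.2, 4.1 and Proposition~4.1]{Sh96}.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item There is a finite set $\mathcal C$ of discrete vectors with this property. Given $D$ and $R,\epsilon>0$, there is a compact $K\subset L/\Lambda$ such that $\nu_\Theta(K)\ge1-\epsilon$ whenever $\Theta$ has degree at most $D$ and $\sigma(\Theta,p)>R$ for all $p\in\mathcal C$.
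\item Each $p_H$, $H\in\cH$, is discrete. Suppose that the $\Theta_i$ have bounded degree, and that $\nu_{\Theta_i}$ converges to a probability measure $\nu$ invariant under a unipotent one-parameter subgroup $W$ of $G$. Then $\nu$ is an integral of measures $g\mu_H$ with $H\in\cH$, $W\subset gHg^{-1}$ and $\limsup_i\sigma(\Theta_i,p_H)<\infty$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:fixed}
A discrete vector fixed by $G$ is fixed by $L$. In particular, $G$ fixes $p_H$ if and only if $H$ is normal in $L$.
\end{lemma}

\begin{proof}
If $G$ fixes the discrete vector $p$, then the closed set $\{g:g^{-1}p\in\Lambda p\}$ contains $G\Lambda$, so it equals $L$. Hence $Lp$ is connected and discrete. For the last assertion, note that $G$ has no nontrivial characters.
\end{proof}

For a connected normal subgroup $G'$ of $G$, let $L(G')$ be the group generated by its conjugates in $L$. Let $N$ be the identity component of the closure of $L(G')\Lambda$. By Ratner's theorem, $\pi(N)$ is closed and carries an $N$-invariant probability measure $\mu_N$. The group $N$ is normalized by $\Lambda$. Since $G$ acts ergodically, $\Ad\Lambda$ is Zariski dense in $\Ad L$ \cite[Theorem~2.3]{Sh91}, so $N$ is normal in $L$. By the measure classification, the $L(G')$-ergodic invariant probability measures are the translates $g\mu_N$. For $f\in C_c(L/\Lambda)$ define
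\[
f^{G'}(\pi(g))=\int f(gy)\,d\mu_N(y).
\]
This function is bounded, $G'$-invariant, and uniformly continuous under left translations. It has the same integral as $f$ against every $L(G')$-invariant probability measure. The operation $f\mapsto f^{G'}$ commutes with left translations, and $f^G$ is the constant $\int f\,d\mu_L$.

\begin{proposition}\label{prop:poly}
Let $G_1$ be a connected normal subgroup of $G$, and let $\Theta_i$ be maps of bounded degree. Assume the following.
\begin{enumerate}
\item[(a)] The sequence $\{\nu_{\Theta_i}\}$ is tight.
\item[(b)] $\sigma(\Theta_i,p_H)\to\infty$ for every $H\in\cH$ such that $G_1$ does not fix $Lp_H$ pointwise.
\item[(c)] For every ideal $\la g'\subsetneq\la g_1$, every subsequence has a further subsequence along which
\[
M_i^{-1}(\partial_j\Theta_i)\Theta_i^{-1}\to E\pmod{\la g'}\quad\text{uniformly on }2B,
\]
for some index $j$, some $M_i\to\infty$, and some nilpotent $E\in\la g_1\setminus\la g'$.
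\end{enumerate}
Then $\int(f-f^{G_1})\,d\nu_{\Theta_i}\to0$ for all $f\in C_c(L/\Lambda)$.
\end{proposition}

\begin{proof}
Let $\nu$ be the limit of a subsequence. Let $G'$ be the largest connected normal subgroup of $G_1$ such that $\nu$ is $L(G')$-invariant. It suffices to show that $G'=G_1$. Suppose not, and apply (c) to $\la g'$. For each $u\in\RR$,
\[
\Theta_i(r+ue_j/M_i)\Theta_i(r)^{-1}\to\exp(uE)\quad\text{in }G/G',
\]
uniformly for $r\in B$. The shift $ue_j/M_i$ tends to $0$, so translation by $\exp(uE)$ does not change $\int f^{G'}d\nu$. Hence it does not change $\int f\,d\nu$, and $\nu$ is invariant under $W=\exp(\RR E)$.

Consider a component $g\mu_H$ given by theorem~\ref{thm:known}(2). By (b), $L(G_1)$ fixes $gp_H$. Let $\la l_1$ be the Lie algebra of $L(G_1)$. Then $\la l_1\cap\Ad(g)\la h$ is an ideal of $\la l_1$ containing $E$. It therefore contains the ideal $\la g_E$ of $\la g$ generated by $E$. The last term $\la k$ of its derived series is a perfect ideal of $\la l_1$ which contains $\la g_E$. Now
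\[
[\la l,\la k]=[\la l,[\la k,\la k]]\subset[[\la l,\la k],\la k]\subset[\la l_1,\la k]\subset\la k .
\]
So $\la k$ is an ideal of $\la l$, and $gHg^{-1}\supset L(G_E)$. Thus $\nu$ is $L(G_E)$-invariant. Since $E\notin\la g'$, this contradicts the choice of $G'$.
\end{proof}

\section{Jets in linear representations}

We give each representation $V$ of $G$ a Euclidean norm for which $\la a$ is self-adjoint and the image of $\la g$ is closed under adjoints. Then weight spaces are orthogonal, and the orthogonal projection onto an invariant subspace commutes with $G$. For $X\in\la a$ write $V=V^+(X)\oplus V^0(X)\oplus V^-(X)$ according to the signs of the eigenvalues of $X$. Denote the projections by $\pr_+$, $\pr_0$, $\pr_-$. Put $D_j=(\partial_j\phi)\phi^{-1}:\Omega\to\la g$.

A smooth function is \emph{flat} at $s$ if it vanishes there with all its derivatives. The gradient of a smooth function vanishes at every density point of its zero set. By iteration we get:
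\begin{equation}\label{eq:flat}
\text{a smooth function is flat at almost every point of its zero set.}
\end{equation}
Given $X$, we say that a vector $v$ is \emph{contracted} at $s$ if $\phi^{(\beta)}(s)v\in V^-(X)$ for all $\beta$.

The next lemma is what allows us to shrink the pieces. Its point is that no derivative occurs in the first term on the right.

\begin{lemma}\label{lem:key}
Let $S\subset\Omega$ be measurable. Suppose that no nonzero vector in an exterior power of $V$ is contracted at a point of $S$. Then for almost every $s\in S$ there are $k$ and $C$ such that
\begin{equation}\label{eq:key}
\|v\|\le C\Bigl(\|\pr_0\phi(s)v\|+\max_{|\beta|\le k}\|\pr_+\phi^{(\beta)}(s)v\|\Bigr),\qquad\forall v\in V .
\end{equation}
\end{lemma}

\begin{proof}
Let $K(s)$ be the common kernel of all the maps $\pr_+\phi^{(\beta)}(s)$. Finitely many of them suffice to cut it out. So we have to show that $\pr_0\phi(s)$ is injective on $K(s)$ for almost every $s\in S$.

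Suppose that this fails on a set $S'$ of positive measure. Shrinking $S'$, we may assume that $l=\dim K(s)\ge1$ is constant on it. We may also assume that $K(s)$ is cut out by a fixed choice of $\dim V-l$ rows of the matrices $\pr_+\phi^{(\beta)}(s)$, with a fixed nonvanishing maximal minor. By Cramer's rule there are smooth maps $v_1,\dots,v_l$, defined near $S'$, whose values form a basis of $K(s)$ for $s\in S'$.

The functions $\pr_+\phi^{(\beta)}v_b$ vanish on $S'$. Differentiating and using \eqref{eq:flat}, we find that $\pr_+\phi^{(\beta)}\partial_jv_b=0$ almost everywhere on $S'$, for all $\beta$. That is, $\partial_jv_b(s)\in K(s)$. Hence $\omega=v_1\wedge\dots\wedge v_l$ satisfies
\begin{equation}\label{eq:omega}
\partial_j\omega(s)\in\RR\,\omega(s)\qquad\text{for almost every }s\in S' .
\end{equation}

For $s\in S'$ the space $\phi(s)K(s)$ lies in $V^0(X)\oplus V^-(X)$ and contains a nonzero vector of $V^-(X)$. Therefore $\phi(s)\omega(s)\in(\wedge^lV)^-(X)$. Suppose that $\phi^{(\beta)}\omega\in(\wedge^lV)^-(X)$ almost everywhere on $S'$. By \eqref{eq:flat} the same holds for
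\[
\partial_j(\phi^{(\beta)}\omega)=\phi^{(\beta+e_j)}\omega+\phi^{(\beta)}\partial_j\omega ,
\]
and then, by \eqref{eq:omega}, for $\phi^{(\beta+e_j)}\omega$. By induction, $\omega(s)$ is contracted at $s$ for almost every $s\in S'$. This contradicts the hypothesis.
\end{proof}

\begin{lemma}\label{lem:direction}
Let $\la s$ be a simple ideal of $\la g$ in which $X$ has a nonzero component. Suppose that no nonzero vector of $\la s$ is contracted at a point of $S$. Then for almost every $s\in S$, some $D_j(s)$ has a nonzero component in $\la s^+(X)$.
\end{lemma}

\begin{proof}
Otherwise, by \eqref{eq:flat}, these components are all flat at some $s\in S$. Then all derivatives of the $D_j$ at $s$ preserve $\la s^-(X)$. Since $\partial_j(\phi v)=D_j\phi v$, every $v\in\phi(s)^{-1}\la s^-(X)$ is contracted at $s$.
\end{proof}

\subsection*{Polynomial approximation}

As $G$ has no compact factors, $\la g$ has a basis of nilpotent elements $E_b$. For small $r$ write $\phi(s+r)=\prod_b\exp(f_{s,b}(r)E_b)\cdot\phi(s)$, with $f_{s,b}$ smooth and $f_{s,b}(0)=0$. Fix $q$ and replace each $f_{s,b}$ by its Taylor polynomial of degree $q$. The resulting map $P_s:\RR^d\to G$ is polynomial in every representation, of degree bounded independently of $s$. It has the same $q$-jet at $0$ as $\phi(s+\cdot)$.

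Given $\ell_i\to0$ with $\|\Ad a_i\|\ell_i^q\to0$, put
\begin{equation}\label{eq:Theta}
\Theta_{i,s}(r)=a_iP_s(\ell_ir).
\end{equation}
Uniformly for $r\in2B$ and for $s$ in a compact set, we have
\begin{align}
\Theta_{i,s}(r)&=\exp(O(\ell_i))\,a_i\phi(s+\ell_ir),\label{eq:approx}\\
(\partial_j\Theta_{i,s})\Theta_{i,s}^{-1}(r)&=\ell_i\Ad(a_i)D_j(s+\ell_ir)+o(1).\label{eq:approxD}
\end{align}
All norms on a space of polynomials of bounded degree are equivalent. So for each $V$ there is $C$ such that
\begin{equation}\label{eq:markov}
\ell_i^{|\beta|}\|a_i\phi^{(\beta)}(s)v\|\le C\sup_{r\in B}\|\Theta_{i,s}(r)v\|,\qquad|\beta|\le q,\ v\in V .
\end{equation}

\section{Lattice vectors nearly fixed by a unipotent flow}

We recall the polynomial case of \cite[Theorem~5.2]{KM}.

\begin{theorem}[Kleinbock, Margulis]\label{thm:KM}
Given $d,n,D$ and $c>0$, there are $C,\alpha>0$ with the following property. Let $\|\cdot\|_r$, $r\in\RR^d$, be a continuous family of Euclidean norms on $\RR^n$. Suppose that the squared covolume of each primitive subgroup of $\ZZ^n$ is a polynomial in $r$ of degree at most $D$, with supremum at least $c$ on $B$. Then for every $\eta>0$, the proportion of $r\in B$ for which $\|v\|_r<\eta$ for some nonzero $v\in\ZZ^n$ is at most $C\eta^\alpha$.
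\end{theorem}

We need a version with an exceptional subgroup; statements of this type appear in \cite{LMMS,dS}. For a primitive subgroup $\Delta$ of a lattice, let $\omega_\Delta$ be the exterior product of a basis of $\Delta$, with $\omega_{\{0\}}=1$.

\begin{lemma}\label{lem:relative}
Let $V_\ZZ$ be a lattice in $V$. Let $\Psi$ be a polynomial map of degree at most $D$ from $\RR^d$ to the injective linear maps of $V$ into a Euclidean space. Then there is a primitive $\Delta\subset V_\ZZ$ with $\sup_B\|\Psi\omega_\Delta\|\le1$ such that, for every $\eta>0$, the proportion of $r\in B$ for which $\|\Psi(r)v\|<\eta$ for some $v\in V_\ZZ\setminus\Delta$ is at most $C\eta^\alpha$. Here $C,\alpha>0$ depend only on $d$, $D$ and $\dim V$.
\end{lemma}

\begin{proof}
Choose $\Delta$ to minimize $M=\sup_B\|\Psi\omega_\Delta\|$. Then $M\le1$. On $V/\RR\Delta$ define $\|v\|_r=\|\Psi(r)(v\wedge\omega_\Delta)\|/M$. For $r\in B$ this is at most $\|\Psi(r)v\|$. If $\Delta'\supset\Delta$ is primitive and $\Delta'/\Delta$ has rank $l\geq1$, the covolume of $\Delta'/\Delta$ is
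\[
M^{-l}\,\|\Psi(r)\omega_{\Delta'}\|\,\|\Psi(r)\omega_\Delta\|^{l-1}.
\]
For polynomials of bounded degree, the supremum of a product is comparable to the product of the suprema. By the minimality of $M$, the supremum of this covolume on $B$ is therefore bounded below. Now apply theorem~\ref{thm:KM} to $V_\ZZ/\Delta$.
\end{proof}

\begin{notation}\label{not:E}
Let $G$ be simple, and let $a_i=\exp(t_iX)$ be as in theorem~\ref{thm:pointwise}. Put $h_i=\sqrt i$, so that $h_i=o(t_i)$. Fix an index $j$ and an eigenvalue $\chi>0$ of $\operatorname{ad}X$. Let $E(s)$ be the component of $D_j(s)$ in the $\chi$-eigenspace; it is nilpotent and smooth in $s$. Let $S$ be the set of $s$ such that $\phi$ is stable at $s$, $E(s)\ne0$, and the components of $D_j$ for larger eigenvalues are flat at $s$.
\end{notation}

\begin{proposition}\label{prop:BC}
Let $V$ be a representation of $G$, $V^G$ its space of fixed vectors, and $V_\ZZ$ any lattice in $V$. Then for almost every $s\in S$,
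\[
\inf_{v\in V_\ZZ\setminus V^G}\Bigl(\|a_i\phi(s)v\|+e^{h_i}\|E(s)a_i\phi(s)v\|\Bigr)\to\infty\qquad\text{as }i\to\infty .
\]
\end{proposition}

\begin{proof}
Let $\pr_G$ denote the projection onto the fixed vectors. By stability, $S$ is, up to a null set, a countable union of compact sets $S_0$ on which, for some $k\ge1$ and $C$,
\begin{equation}\label{eq:stable}
\|\omega-\pr_G\omega\|\le C\max_{|\beta|\le k}\|\pr_+\phi^{(\beta)}(s)\omega\|
\end{equation}
for all $\omega$ in all exterior powers of $V$. Fix such an $S_0$. Choose $\kappa>0$ at most equal to each positive eigenvalue of $X$ on these exterior powers. Put $\ell_i=e^{-\kappa t_i/2k}$, and define $\Theta_{i,s}$ by \eqref{eq:Theta} with $q\ge k$ large enough. Let $\epsilon=1/(2\dim V)$. For $s\in S_0$ define $\Psi_{i,s}(r):V\to V\oplus V$ by
\[
\Psi_{i,s}(r)v=e^{-\epsilon h_i}\bigl(\Theta_{i,s}(r)v,\ e^{h_i}E(s)\Theta_{i,s}(r)v\bigr).
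\]
Let $\Delta_{i,s}$ be the subgroup given by lemma~\ref{lem:relative}.

\begin{claim}\label{cl:Delta}
For all large $i$, all $s\in S_0$ and all $v\in\Delta_{i,s}$, we have $\|v\|\le2\|\pr_Gv\|$.
\end{claim}

Suppose not. Along a subsequence the claim fails at points $s_i\in S_0$, and the spaces $\RR\Delta_{i,s_i}$ have a fixed dimension $l\ge1$ and converge to a subspace $V_0\not\subset V^G$. Let $\omega_i=\omega_{\Delta_{i,s_i}}$. Its norm is bounded below, since it lies in the lattice $\wedge^lV_\ZZ$. Projection to the first summand gives
\[
\sup_B\|\Theta_{i,s_i}\omega_i\|\le e^{l\epsilon h_i}\le e^{h_i/2}.
\]
By \eqref{eq:markov} and \eqref{eq:stable}, $\|\omega_i-\pr_G\omega_i\|=O(e^{h_i/2-\kappa t_i/2})\to0$. Hence $V_0$ is $G$-invariant.

Now compose $\Psi_{i,s_i}(0)$ with the orthogonal projection onto $V_0\oplus V_0$. The projection onto $V_0$ commutes with $G$, and $G$ acts on $V_0$ with determinant $1$. Also the projection of $\omega_i$ to $\wedge^lV_0$ has norm $(1+o(1))\|\omega_i\|$. Writing $E_i$ for the restriction of $E(s_i)$ to $V_0$, we get
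\[
1\ge\|\Psi_{i,s_i}(0)\omega_i\|\ge(1+o(1))\,e^{-l\epsilon h_i}\det(I+e^{2h_i}E_i^*E_i)^{1/2}\|\omega_i\|
\ge(1+o(1))\,e^{h_i/2}\|E_i\|\,\|\omega_i\|.
\]
Since $\la g$ is simple, it acts faithfully on $V_0$, and so $\|E_i\|$ is bounded below. This is a contradiction, and the claim follows.

Fix $R>0$. Call $s'\in S_0$ \emph{$i$-bad} if there is $v\in V_\ZZ$ with $\|v\|>2R$ such that $w=a_i\phi(s')v$ satisfies $\|w\|+e^{h_i}\|E(s')w\|\le R$. Cover $S_0$ by $O(\ell_i^{-d})$ balls of radius $\ell_i$ with centres $s\in S_0$. Let $s'=s+\ell_ir$ be $i$-bad, with $r\in B$ and $i$ large. Since $\|\pr_Gv\|\le\|w\|\le R$, the claim shows that $v\notin\Delta_{i,s}$. Further, $\|E(s)-E(s')\|=O(\ell_i)$ and $e^{h_i}\ell_i\to0$. So \eqref{eq:approx} gives $\|\Psi_{i,s}(r)v\|<2Re^{-\epsilon h_i}$. By lemma~\ref{lem:relative}, the $i$-bad points have measure $O(e^{-\alpha\epsilon\sqrt i})$. By the Borel--Cantelli lemma, almost every point is $i$-bad for only finitely many $i$.

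There remain the finitely many $v\in V_\ZZ\setminus V^G$ with $\|v\|\le2R$. For each of them, \eqref{eq:flat} and \eqref{eq:stable} show that $\pr_+\phi(s)v\ne0$ almost everywhere on $S_0$, and then $\|a_i\phi(s)v\|\to\infty$. As $R$ is arbitrary, the proposition follows.
\end{proof}

\section{Proofs of the main results}

\subsection*{Translates of smooth measures}

\noindent{\it Proof of theorem~\ref{thm:main}.}
Write $a_i=\exp X_i$. Let $\Sigma$ be the finite set of weights of $\la a$ on the exterior powers of $V_L$. It contains the roots of $G$. Call the sequence \emph{regular} if the following hold:
\begin{itemize}
\item $X_i/\|X_i\|$ converges;
\item $\Sigma=\Sigma^+\cup\Sigma^b\cup\Sigma^-$, where $\chi(X_i)$ tends to $+\infty$, stays bounded, or tends to $-\infty$, respectively;
\item $\chi(X_i)/\chi'(X_i)$ converges in $[-\infty,\infty]$ for all $\chi,\chi'\in\Sigma^+\cup\Sigma^-$.
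\end{itemize}
Two weights in $\Sigma^+\cup\Sigma^-$ have the same \emph{scale} if the last limit is finite and nonzero. Every subsequence has a regular subsequence, so it suffices to treat regular sequences. For the same reason we may pass to further subsequences whenever we wish.

Let $V[\Sigma']$ denote the sum of the weight spaces of $V$ with weights in $\Sigma'$. Each simple factor of $G$ has a root in $\Sigma^+$. Semistability implies:
\begin{enumerate}
\item[(S)] for $\lambda$-almost every $s$, no nonzero $v$ in an exterior power $V$ of $V_L$ has $\phi^{(\beta)}(s)v\in V[\Sigma^-]$ for all $\beta$.
\end{enumerate}
The condition in part (2) becomes:
\begin{enumerate}
\item[(N)] for each non-normal $H\in\cH$, we have $\phi(s)p_H\notin V_L[\Sigma^b\cup\Sigma^-]$ for $\lambda$-almost every $s$.
\end{enumerate}
Both conditions depend on the sequence only through the partition of $\Sigma$. By \eqref{eq:flat} and lemma~\ref{lem:fixed}, stability implies (N). So (3) follows from (2).

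For a discrete vector $p$, a subspace $V'\subset V_L$ and $R,\eta\ge0$, let $Z(p,V',R,\eta)$ be the set of all $\pi(g)$, $g\in L$, such that $gp$ is at distance at most $\eta$ from the closed ball of radius $R$ in $V'$. As $p$ is discrete, these sets are closed, and they decrease to $Z(p,V',R,0)$ as $\eta\to0$. Moreover:
\begin{enumerate}
\item[(Z1)] any given compact set is disjoint from $Z(p,V',R,R)$ for small $R$;
\item[(Z2)] $\mu_L(Z(p,V',R,0))=0$ unless $Lp\subset V'$.
\end{enumerate}
The reason for (Z2) is that $\{g:gp\in V'\}$ is an analytic subset of the connected group $L$.

\medskip\noindent{\it Necessity of (N).}
Suppose that $\mu_i\to\mu_L$ and that (N) fails for $H$. Put $V'=V_L[\Sigma^b]$. For some $R$ and all $s$ in a set of positive measure, the distance from $a_i\phi(s)p_H$ to the ball of radius $R$ in $V'$ tends to $0$. Hence $\mu_L(Z(p_H,V',R,\eta))$ is bounded below as $\eta\to0$. By (Z2), $Lp_H\subset V'$. Thus all weights of the $G$-module spanned by $Lp_H$ lie in $\Sigma^b$. The roots of a simple factor acting nontrivially on this module are differences of such weights. So $G$ acts trivially, and $H$ is normal by lemma~\ref{lem:fixed}. This is a contradiction.

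\medskip\noindent{\it Tightness and sufficiency.}
We prove, by induction on the number of scales, that (S) implies tightness and that (S) and (N) together imply $\mu_i\to\mu_L$. Put
\[
t_i=\|X_i\|,\quad X=\lim X_i/t_i,\quad\Sigma_0=\{\chi\in\Sigma:\chi(X)=0\},\quad\tau_i=\max_{\chi\in\Sigma_0}|\chi(X_i)| .
\]
Then $\tau_i=o(t_i)$, and there is $\kappa>0$ with $|\chi(X_i)|\ge\kappa t_i$ for all $\chi\in\Sigma\setminus\Sigma_0$ and large $i$. Let $G_1$ be the product of the simple factors in which $X$ has a nonzero component.

Either $\{\tau_i\}$ is bounded or $\tau_i\to\infty$. The first case occurs exactly when there is only one scale, and then $G_1=G$.

In the second case we construct a slower sequence. Let $X_i''$ be the orthogonal projection of $X_i$ onto the orthogonal complement of $\bigcap_{\chi\in\Sigma_0}\ker\chi$. Then $\|X_i''\|=O(\tau_i)$. For a large constant $M$ put
\[
X_i'=X_i''+M\tau_iX,\qquad a_i'=\exp X_i' .
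\]
For $\chi\in\Sigma_0$ we have $\chi(X_i')=\chi(X_i)$. For $\chi\notin\Sigma_0$, the number $\chi(X_i')$ has the sign of $\chi(X)$, and
\begin{equation}\label{eq:slow}
2\tau_i\le|\chi(X_i')|\le C\tau_i .
\end{equation}
After passing to a subsequence, $\{a_i'\}$ is regular. It defines the same partition of $\Sigma$ as $\{a_i\}$. It has one scale fewer, because the fastest scale has merged with that of $\tau_i$. So the induction hypothesis applies to the corresponding measures $\mu_i'$. Note also that $a_i'a_i^{-1}\in G_1$, since the roots of the other factors lie in $\Sigma_0$.

From now on, projections and contracted vectors refer to $X$. Since $V^-(X)\subset V[\Sigma^-]$, condition (S) gives the hypotheses of lemmas~\ref{lem:key} and~\ref{lem:direction}. Approximating $\lambda$ in total variation by its normalized restrictions, we may assume that it is carried by a compact set $S$ on which \eqref{eq:key} holds for $V_L$ with fixed $k\ge1$ and $C$. Put $\ell_i=e^{-\kappa t_i/2k}$, and define $\Theta_{i,s}$ by \eqref{eq:Theta} with $q\ge k$ large enough.

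\begin{claim}\label{cl:transfer}
Let $s\in S$, $v\in V_L$ and $\sup_B\|\Theta_{i,s}v\|\le R$. Then $\|v\|\le CRe^{\tau_i}$. If $\tau_i\to\infty$, then $a_i'\phi(s)v$ is within $\epsilon_iR$ of the ball of radius $R$ in $V_L^0(X)$. Here $C$ and $\epsilon_i\to0$ do not depend on $s$, $v$ or $R$.
\end{claim}

Indeed, \eqref{eq:markov} gives $\|\pr_+\phi^{(\beta)}(s)v\|\le CRe^{-\kappa t_i/2}$ for $|\beta|\le k$. Also $\|a_i\pr_0\phi(s)v\|\le R$, so that $\|\pr_0\phi(s)v\|\le Re^{\tau_i}$. The first assertion now follows from \eqref{eq:key}. For the second, $a_i'$ and $a_i$ agree on $V_L^0(X)$, while by \eqref{eq:slow}
\[
\|a_i'\pr_+\phi(s)v\|\le CRe^{C\tau_i-\kappa t_i/2},\qquad\|a_i'\pr_-\phi(s)v\|\le CRe^{-\tau_i}.
\]

\begin{claim}\label{cl:rare}
For every discrete vector $p$,
\[
\lim_{R\to0}\ \limsup_{i}\ \lambda\{s:\sigma(\Theta_{i,s},p)\le R\}=0 .
\]
If (N) holds, then $\sigma(\Theta_{i,s},p_H)\to\infty$ in $\lambda$-measure for each $H\in\cH$ such that $G_1$ does not fix $Lp_H$ pointwise.
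\end{claim}

First let $\{\tau_i\}$ be bounded. By claim~\ref{cl:transfer}, only vectors $\gamma p$ of norm $O(R)$ can give $\sigma(\Theta_{i,s},p)\le R$. For small $R$ there are none, and for any $R$ there are finitely many. An $H$ as in the claim is not normal, and $\gamma p_H$ is a multiple of $p_{\gamma H\gamma^{-1}}$. So (N) gives $\|a_i\phi(s)\gamma p_H\|\to\infty$ almost everywhere. This proves the claim in the first case.

Now let $\tau_i\to\infty$. By claim~\ref{cl:transfer},
\[
\lambda\{s:\sigma(\Theta_{i,s},p)\le R\}\le\mu_i'\bigl(Z(p,V_L^0(X),R,\epsilon_iR)\bigr).
\]
The first assertion follows from (Z1) and the tightness of $\{\mu_i'\}$. If (N) holds, then $\mu_i'\to\mu_L$. For $p=p_H$ the right side then tends to $0$ by (Z2), unless $Lp_H\subset V_L^0(X)$. In the latter case $X$ annihilates the $G$-module spanned by $Lp_H$. So does the ideal $\la g_1$ generated by $X$, and this was excluded. The claim is proved.

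\begin{claim}\label{cl:c}
For almost every $s\in S$, the maps $\Theta_{i,s}$ satisfy condition (c) of proposition~\ref{prop:poly}.
\end{claim}

Choose a basis of $\la g$ consisting of $\la a$-eigenvectors, each lying in a simple ideal. By \eqref{eq:flat} we may assume that each coordinate of each $D_j$ is either nonzero or flat at $s$. Replacing $s$ by $s+\ell_ir$ multiplies the nonzero coordinates by $1+o(1)$. The flat ones contribute $o(1)$ to \eqref{eq:approxD}.

Given $\la g'\subsetneq\la g_1$, let $\la g''$ be the complementary ideal in $\la g$. By lemma~\ref{lem:direction}, for almost every $s$ some $D_j(s)$ has a nonzero component in $\la g''\cap\la g^+(X)$. Let $M_i$ be the norm of the $\la g''$-component of $\ell_i\Ad(a_i)D_j(s)$. Then $M_i\ge c\ell_ie^{\kappa t_i}\to\infty$ for some $c>0$. The coordinates outside $\la g^+(X)$ are $O(\ell_ie^{\tau_i})=o(M_i)$. So the normalized $\la g''$-component accumulates only at unit vectors of $\la g''\cap\la g^+(X)$. Such vectors are nilpotent and lie in $\la g_1\setminus\la g'$. This proves the claim.

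\medskip
Let $F$ be a bounded function on $L/\Lambda$ which is uniformly continuous under left translations. By \eqref{eq:approx} and the continuity of translation in $L^1(\RR^d)$,
\begin{equation}\label{eq:average}
\int F\,d\mu_i-\int\Bigl(\int F\,d\nu_{\Theta_{i,s}}\Bigr)d\lambda(s)\to0 .
\end{equation}
Together with claim~\ref{cl:rare} and theorem~\ref{thm:known}(1), this shows that $\{\mu_i\}$ is tight.

Assume (N), and let $f\in C_c(L/\Lambda)$. By a diagonal argument we may assume that the convergence in the second part of claim~\ref{cl:rare} holds almost everywhere, for all the $H$ concerned. Fix $R>0$, and let $I(s)$ be the set of $i$ with $\sigma(\Theta_{i,s},p)>R$ for all $p\in\mathcal C$. For almost every $s$, proposition~\ref{prop:poly} shows that $\int(f-f^{G_1})\,d\nu_{\Theta_{i,s}}\to0$ as $i\to\infty$ in $I(s)$. By claim~\ref{cl:rare}, $\limsup_i\lambda\{s:i\notin I(s)\}$ tends to $0$ with $R$. Hence dominated convergence and \eqref{eq:average} give
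\[
\int f\,d\mu_i-\int f^{G_1}d\mu_i\to0 .
\]
If $\{\tau_i\}$ is bounded, then $f^{G_1}$ is the constant $\int f\,d\mu_L$. Otherwise, since $a_i'a_i^{-1}\in G_1$,
\[
\int f^{G_1}d\mu_i=\int f^{G_1}d\mu_i'\to\int f^{G_1}d\mu_L=\int f\,d\mu_L .
\]
This completes the induction. \qed

\subsection*{Individual trajectories}

The reduction to a law of large numbers follows an idea of Chaika and Eskin \cite{CE} and Shi \cite{Shi}. Quantitative non-divergence is also an ingredient of the proof in \cite{SW}.

\medskip\noindent{\it Proof of theorem~\ref{thm:pointwise}.}
By lemma~\ref{lem:direction} and \eqref{eq:flat}, the finitely many sets $S$ of notation~\ref{not:E} cover almost all of $\Omega$. Fix one of them. By separability it suffices to consider one function $f$. Put $F_i(s)=f(a_i\pi(\phi(s)))$.

Work on a closed dyadic cube contained in $\Omega$. For small $\rho$, let $\mathbb E_\rho$ denote averaging in the $j$-th variable over the dyadic intervals with length in $(\rho/2,\rho]$. For large $i$ put
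\[
\rho_i^\pm=e^{-\chi t_i\pm h_i},\qquad\xi_i=\mathbb E_{\rho_i^-}F_i-\mathbb E_{\rho_i^+}F_i .
\]
The $\xi_i$ are uniformly bounded. They satisfy $\int\xi_i\xi_l=0$ when $\rho_l^+\le\rho_i^-$, and this holds if $l-i\ge C\sqrt l$. Hence $\|\frac1n\sum_{i\le n}\xi_i\|_2^2=O(n^{-1/2})$. These averages therefore tend to $0$ almost everywhere along the fourth powers, and by boundedness along all $n$. It remains to show that, for almost every $s\in S$,
\begin{equation}\label{eq:twolimits}
\mathbb E_{\rho_i^-}F_i(s)-F_i(s)\to0,\qquad\mathbb E_{\rho_i^+}F_i(s)\to\int f\,d\mu_L .
\end{equation}

Fix $s\in S$ and write $E=E(s)$. For $|u|\le e^{h_i}$, the curve $u\mapsto a_i\phi(s+ue^{-\chi t_i}e_j)$ has logarithmic derivative $E+O(e^{-ct_i})$ for some $c>0$, by the definition of $S$. Since $\|\Ad\exp(uE)\|=e^{O(h_i)}$ and $h_i=o(t_i)$, it follows that
\[
a_i\phi(s+ue^{-\chi t_i}e_j)=\exp(o(1))\exp(uE)\,a_i\phi(s),\qquad\text{uniformly for }|u|\le e^{h_i}.
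\]
This gives the first limit in \eqref{eq:twolimits}. It also gives $\mathbb E_{\rho_i^+}F_i(s)=\int f\,d\nu_{\Theta_i}+o(1)$, where
\[
\Theta_i(r)=\exp((u_i+T_ir)E)\,a_i\phi(s),\qquad r\in[-1,1],
\]
with $e^{h_i}/4<T_i\le e^{h_i}/2$ and $|u_i|\le T_i$. Consider the value and the derivative of the polynomial $\Theta_iv$ at $r=-u_i/T_i$. In any representation we obtain
\[
\sup_{[-1,1]}\|\Theta_iv\|\ge c\bigl(\|a_i\phi(s)v\|+e^{h_i}\|Ea_i\phi(s)v\|\bigr).
\]
By proposition~\ref{prop:BC}, for almost every $s\in S$ the left side tends to infinity, uniformly over the vectors of any given lattice that are not fixed by $G$.

We check the conditions of proposition~\ref{prop:poly} with $G_1=G$. Condition (c) is clear.

For (a), apply the last statement to the lattices $\wedge^l\ZZ^N$. Their nonzero $G$-fixed vectors have norm at least $1$. So theorem~\ref{thm:KM} and Mahler's criterion show that the images of the $\nu_{\Theta_i}$ in $\SL_N(\RR)/\SL_N(\ZZ)$ are tight. The map from $L/\Lambda$ to that space is proper \cite[Theorem~1.13]{Rag}, which proves (a).

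For (b), each $H\in\cH$ is the identity component of the real points of a $\QQ$-subgroup \cite[Proposition~3.2]{Sh91}. Hence $\Lambda p_H$ lies in a lattice of $V_L$. If $H$ is not normal, no vector of $\Lambda p_H$ is fixed by $G$, by lemma~\ref{lem:fixed}. This proves (b), and the second limit in \eqref{eq:twolimits} follows. \qed

\subsection*{Manifolds of matrices}

Put $N=m+n$.

\begin{lemma}\label{lem:dynkin}
Let $F$ be a connected algebraic subgroup of $\SL_N(\CC)$ which is irreducible on $\wedge^n\CC^N$. Suppose that its Lie algebra contains a diagonalizable element $X$ with $m$ positive and $n$ negative real eigenvalues. Then $F=\SL_N(\CC)$.
\end{lemma}

\begin{proof}
The group $F$ is semisimple, and is irreducible on $\CC^N$ and on $\wedge^m\CC^N$. Replacing $X$ by $-X$ if necessary, assume $m\le n$. Take a Cartan subalgebra containing $X$.

Let $m=1$. Each Weyl orbit of weights of $\CC^N$ has sum zero, so it contains the unique weight which is positive on $X$. Thus the weights are simple and form one orbit. Suppose they satisfy a real linear relation which is not a multiple of their sum. Then they satisfy a nontrivial relation with nonnegative coefficients which omits one weight. By transitivity it may be taken to omit the positive weight, which is impossible. So $F$ has rank $N-1$, and $F=\SL_N(\CC)$.

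Let $m\ge2$ and $F\ne\SL_N(\CC)$. By Dynkin's classification \cite{Dy} (see also \cite[Table~1]{Se}), one of the following holds:
\begin{enumerate}
\item[(i)] $F$ preserves a nondegenerate symmetric or alternating form;
\item[(ii)] $m=2$, and $F$ is $\SL_r$ acting on $S^2\CC^r$ with $r\ge3$, or on $\wedge^2\CC^r$ with $r\ge5$;
\item[(iii)] $F$ is $\operatorname{Spin}_{10}$ with $N=16$ and $m\le3$, or $E_6$ with $N=27$ and $m\le4$.
\end{enumerate}
In (i) the spectrum of $X$ is symmetric, so $m=n$. But $\wedge^m\CC^{2m}$ is reducible under the orthogonal and symplectic groups.

In (ii) let $x_1\ge\dots\ge x_r$ be the eigenvalues of $X$ on $\CC^r$; their sum is zero. For $S^2\CC^r$ we would have $x_2<0$ and $x_1+x_3<0$. For $\wedge^2\CC^r$ we would have $x_1+x_4<0$ and $x_2+x_3<0$. In both cases the sum would be negative.

In (iii) the Weyl group is transitive on the weights, and some four weights (for $\operatorname{Spin}_{10}$) or three weights (for $E_6$) have sum zero. Every Weyl translate of this set contains a weight which is positive on $X$. Averaging gives $m\ge16/4$ or $m\ge27/3$, a contradiction.
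\end{proof}

\noindent{\it Proof of corollary~\ref{cor:matrices}.}
Let $Y$ be nondegenerate at $s$. The polynomials $Q$ for which $Q\circ\phi$ is flat at $s$ form a prime ideal, because formal power series form a domain. Let $Z\subset\mathbf G=\SL_N(\CC)$ be its zero set. Then $Z$ is irreducible, and a polynomial vanishes on $Z$ if and only if it belongs to the ideal. A sum of squares of real functions is flat only if each term is. So, by the real Nullstellensatz, the real points of $Z$ are Zariski dense in $Z$.

Suppose that $\phi$ is not stable at $s$. Finitely many $\phi^{(\beta)}(s)$ span all the others. So there are a representation $V$ without nonzero fixed vectors, a nonzero $v\in V$, and a subsequence along which each $a_i\phi^{(\beta)}(s)v$ is bounded. We may assume that each weight of $V$ on $\log a_i$ is bounded or tends to $\pm\infty$. Take $i$ large, and let $X$ be the orthogonal projection of $\log a_i$ onto the common kernel of the bounded weights. The first $m$ diagonal entries of $X$ are positive and the rest are negative. Moreover
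\begin{equation}\label{eq:Zbounded}
\lim_{t\to\infty}\exp(tX)gv\ \text{ exists for every }g\in Z .
\end{equation}
As in \cite{Y,SY2}, we distinguish two cases by means of invariant theory.

\medskip\noindent{\it Case 1: $0\in\overline{\mathbf Gv}$.}
By the form of Kempf's theorem \cite{Ke} given in \cite[Proposition~2.2]{SY2}, there are nonzero $w_l\in\wedge^l\RR^N$, integers $k_l\ge0$ not all zero, and $b,C>0$ such that
\begin{equation}\label{eq:kempf}
\prod_{l=1}^{N-1}\|gw_l\|^{k_l}\le C\|gv\|^b,\qquad\forall g\in G .
\end{equation}
Fix $l$, and choose a standard basis vector $e_{J_0}$ occurring in $w_l$. Choose a set $I$ of size $l$ with $J_0\cap[1,m]\subset I\subset[1,m]$ if $l\le m$, and with $[1,m]\subset I\subset[1,m]\cup J_0$ if $l>m$. Then $X$ has a positive eigenvalue on $e_I$.

The coefficient of $e_I$ in $u(Y)e_J$ is either zero or, up to sign, the minor of $Y$ with rows indexed by $I\setminus J$ and columns by $J\setminus I$ (compare \cite{KMW}). The latter happens for $J=J_0$, and distinct $J$ give distinct minors. By nondegeneracy, the coefficient of $e_I$ in $gw_l$ does not vanish identically on $Z$. So there is a real $g\in Z$ with $\|\exp(tX)gw_l\|\to\infty$ for all $l$. This contradicts \eqref{eq:Zbounded} and \eqref{eq:kempf}.

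\medskip\noindent{\it Case 2: the closed orbit $O$ in $\overline{\mathbf Gv}$ is not $\{0\}$.}
By Luna's slice theorem \cite{Lu}, there is an equivariant morphism $\overline{\mathbf Gv}\to O$. Let $v'$ be the image of $v$, and $F$ the identity component of its stabilizer. Then $F\ne\mathbf G$, and $F$ is reductive because $O$ is affine. By \eqref{eq:Zbounded}, for $g\in Z$ the limit $v_g=\lim\exp(tX)gv'$ exists in $O$. It is annihilated by $X$.

Let $V^{\le0}$ be the complexification of $V^0(X)\oplus V^-(X)$. Let $P\subset\mathbf G$ be the parabolic subgroup whose Lie algebra $\la p$ is the sum of the nonpositive eigenspaces of $\operatorname{ad}X$. The tangent space of $O$ at $v_g$ meets $V^{\le0}$ in $\la pv_g$. So $Pv_g$ is a neighbourhood of $v_g$ in $O\cap V^{\le0}$. Hence $gv'=pv_g$ for some $p\in P$, and $X_g=\Ad(g^{-1}p)X$ lies in the Lie algebra of $F$.

Since $P$ preserves the span of $e_{m+1},\dots,e_N$, the vector $\omega_g=g^{-1}(e_{m+1}\wedge\dots\wedge e_N)$ spans the eigenspace of $X_g$ in $\wedge^n\CC^N$ for its least eigenvalue. Fix a decomposition of $\wedge^n\CC^N$ into irreducible $F$-modules. Each $\omega_g$ then lies in one summand. As $Z$ is irreducible, they all lie in the same summand. For $g=u(Y)$ the coordinates of $\omega_g$ are, up to sign, the minors of $Y$. So the $\omega_g$, $g\in Z$, span $\wedge^n\CC^N$. Thus $F$ is irreducible on $\wedge^n\CC^N$, contrary to lemma~\ref{lem:dynkin}.

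\medskip
This proves stability. Now fix $\epsilon<1$. The unimodular lattices having no nonzero vector of supremum norm at most $\epsilon$ form a nonempty open set. The system in the corollary is solvable exactly when $a_iu(Y(s))\ZZ^N$ is outside this set. Suppose it were solvable for all $i\ge i_0$ and all $s$ in a set of positive measure. Then theorem~\ref{thm:main}(3), with $L=G$, $\Lambda=\SL_N(\ZZ)$ and $\lambda$ carried by that set, would be contradicted. Let $\epsilon\to1$ along a sequence to finish the proof. \qed

\begin{remark}\label{rem:schubert}
The variety $Z$ can be defined for any algebraic $G$. Let $\{a_i\}$ tend to infinity along an algebraic one-parameter subgroup. If $\phi$ is not semistable at $s$, then there is $v\ne0$ with $a_igv\to0$ for all real $g\in Z$. By \cite[\S2]{Y}, such $g$ project into a finite union of unstable Schubert varieties. Since $Z$ is irreducible, it projects into one of them.
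\end{remark}

\section{Two examples}

\begin{example}\label{ex:flat}
There is a smooth curve which meets every algebraic curve in a $\lambda$-null set, and for which all the mass escapes. Take $L=G=\SL_3(\RR)$, $\Lambda=\SL_3(\ZZ)$, $m=1$ and $n=2$. Let $K=\bigcap K_i$ be a Cantor set of positive measure, where the $K_i$ are decreasing finite unions of disjoint closed intervals with lengths tending to $0$. Let $\lambda$ be the normalized Lebesgue measure on $K$.

Choose inductively integers $q_i\ge i$ and smooth functions $h_i$ as follows. The function $h_i$ is locally constant near $K_i$, and takes distinct values in $q_i^{-1}\ZZ$ on the components of $K_i$. Also $\|h_{i+1}-h_i\|_{C^i}\le\epsilon_i$, where $\epsilon_i=\min(\epsilon_{i-1}/2,e^{-3q_i})$ and $\epsilon_0=1$. The limit $h$ is smooth, and $|h-h_i|\le2e^{-3q_i}$. It is injective on $K$, and $h'=0$ on $K$.

Put $\phi(s)=u(s,h(s))$ and $a_i=\diag(e^{2q_i},e^{-q_i},e^{-q_i})$. For $s\in K$, the matrix $a_i\phi(s)$ maps the integer vector $(-q_ih_i(s),0,q_i)$ to a vector of norm $O(q_ie^{-q_i})$. So all the mass escapes.

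On the other hand, suppose a polynomial $Q$ satisfies $Q(s,h(s))=0$ on a subset of $K$ of positive measure. By \eqref{eq:flat}, $(\partial_1^kQ)(s,h(s))=0$ for all $k$, almost everywhere on that subset. So $Q(\cdot,y)$ vanishes for infinitely many $y$, and $Q=0$.
\end{example}

\begin{example}\label{ex:weak}
Let $m=n=2$, and consider the surface of real matrices with $Y^2=-I$. The graphs of these matrices are complex lines for the complex structure $J=\left(\begin{smallmatrix}0&-I\\I&0\end{smallmatrix}\right)$ on $\RR^4$. The complex lines meeting a given real plane nontrivially form a circle or a point. Hence the surface is weakly non-planar in the sense of \cite{BKM}. We show that Dirichlet's theorem with equal weights can nevertheless be improved for every such $Y$ whose off-diagonal entries are not integers.

Let $a_t=\diag(e^t,e^t,e^{-t},e^{-t})$. The lattice $a_tu(Y)\ZZ^4$ is invariant under
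\[
a_tu(Y)Ju(Y)^{-1}a_t^{-1}=\begin{pmatrix}Y&0\\e^{-2t}I&-Y\end{pmatrix}.
\]
Suppose no improvement is possible. Then these lattices accumulate, as $t\to\infty$, at a lattice with no nonzero point in $(-1,1)^4$. This lattice is invariant under $\diag(Y,-Y)$. By Haj\'os's theorem \cite{Ha}, after a permutation of the coordinates it has an upper unitriangular basis. So it contains the first coordinate vector in the new order, and the last nonzero coordinate of each of its vectors is an integer. Applying $\diag(Y,-Y)$ to that coordinate vector shows that an off-diagonal entry of $Y$ is an integer.
\end{example}

\end{document}
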